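\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\def\e{\varepsilon} \def\s{\sigma}
\def\Z{\mathbb{Z}} \def\R{\mathbb{R}} \def\C{\mathbb{C}} \def\N{\mathbb{N}}
\def\cP{\mathcal{P}} \def\cS{\mathcal{S}}
\def\cN{\mathcal{N}} \def\cA{\mathcal{A}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\begin{document}

\title{Narrow Gates and Fractal Trajectories for Polygonal Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a convex polygon with a billiard trajectory which is neither
periodic nor dense in any open set. The Hausdorff dimension of its closure
lies strictly between $1$ and $2$. In a right triangle, by contrast, we show
that every trajectory with infinitely many directions is dense in the table.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

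A billiard trajectory in a rational polygon which never hits a vertex is either
periodic or dense in some region of the table. Zemlyakov suggested that in any
polygon such a trajectory is either periodic or dense in the whole table. In
1983 Galperin gave counterexamples in convex polygons~\cite{Gal}. Tokarsky
found that Galperin's example in a triangle is incorrect~\cite{To}, and examples
in isosceles triangles were obtained in 2024 by Slipantschuk, Bandtlow and
Just~\cite{SBJ}. These examples come from interval exchanges, so the
trajectory is still dense in a region. They leave the weak form of the
dichotomy undecided: \emph{must a non-periodic trajectory in a polygon be dense
somewhere, or can its closure be a fractal?} To our knowledge this question has
remained open. Galperin, Kr\"uger and Troubetzkoy proved that the closure
always contains a vertex~\cite{GKT}. The recent proof of ergodicity for
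irrational triangles~\cite{O} describes almost every trajectory, but not the
exceptional ones.

In Theorem~\ref{thm1} we show that the weak dichotomy is false, even for convex
polygons. There is a trajectory whose closure is a Cantor family of chords. Its
Hausdorff dimension is larger than $1$, and its upper box dimension can be made
as close to $1$ as we wish.

We then ask whether this can happen in the simplest irrational tables. In
Theorem~\ref{thm2} we show that it cannot happen in a right triangle. There
\emph{every} trajectory with infinitely many directions is dense in the table,
and the number of directions needed to reach a given disc is bounded
independently of the trajectory. This theorem uses the preprint~\cite{O};
Theorem~\ref{thm1} does not.

Our starting point for Theorem~\ref{thm2} is the method of Schmeling and Troubetzkoy~\cite{ST}. To
estimate the set of orbits in a generalized parallelogram which never return to
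their initial direction, they note that such orbits must pass through gates.
Diophantine approximation provides very narrow gates, and comparing their width
with the number of beams bounds the box dimension. For Theorem~\ref{thm2} we
build gates whose only openings lie in a prescribed disc. The proof of
Theorem~\ref{thm1} has some resemblance to their argument: we choose the angles so that certain integer combinations of
them are extremely small, and we steer a trajectory through a nested sequence
of correspondingly narrow gates. Comparing the number of beams with their width
again bounds the dimension.

To make the nesting go on forever, we arrange that the first return map to the
gates is a rescaled copy of the original system. The idea of a system which
simulates itself comes from cellular automata and tilings, see
G\'acs~\cite{Gac} and Durand, Romashchenko and Shen~\cite{DRS}. We store the
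program in a single integer by the Chinese remainder theorem, as in G\"odel's
$\beta$-function. Computation with light rays was studied by Reif, Tygar and
Yoshida~\cite{RTY}. No result of these three papers is used.

Section~\ref{sec2} contains the background on dimension and trajectories, and
introduces a linear model of a system of thin beams. In Section~\ref{sec3} we
construct a linear model which reproduces itself; no geometry is involved
there. The two billiard theorems are stated and proved in Section~\ref{sec4}.

Our polygons have very many sides. We do not know whether a fractal trajectory
exists in some triangle.

\section{Preliminaries}\label{sec2}

\subsection{Dimension}
We write $\dim_H$ for Hausdorff dimension and $\dim_{UB}$ for upper box
dimension, and refer to \cite{F} for their properties. We have
$\dim_H\le\dim_{UB}$, and $\dim_{UB}$ can be computed along any geometric
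sequence of scales. A set with $\dim_H<1$ is totally disconnected.

\begin{lemma}\label{lmar}
Let $C\subset\R^2$ be compact with $\dim_HC>0$, and let $I$ be a nondegenerate
interval. Then the set $\{(t,x+yt): t\in I,\ (x,y)\in C\}$ has Hausdorff
dimension larger than $1$.
\end{lemma}

\begin{proof}
By Marstrand's projection theorem, the section over almost every $t\in I$ has
dimension $\min(1,\dim_HC)>0$. By Marstrand's slicing theorem, a plane set of
dimension $d$ meets almost every vertical line in a set of dimension at most
$\max(0,d-1)$. See \cite[Chapters 6 and 7]{F}.
\end{proof}

\subsection{Trajectories}
A \emph{trajectory} is a forward infinite billiard path which hits no vertex.
Its closure is taken in the table unless we say otherwise. The following fact
is classical.

\begin{lemma}\label{lfin}
A trajectory with finitely many directions is periodic, or its closure has
nonempty interior.
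\end{lemma}

\begin{proof}
Pass to the double of the polygon. The rays which leave a side in one of the
finitely many directions form a finite union of intervals. On them the billiard
map is a partially defined injective translation of finitely many subintervals.
Extend it to an interval exchange. An orbit of an interval exchange which avoids
the discontinuities is periodic or dense in a finite union of
intervals~\cite[Section 14.5]{KH}.
\end{proof}

\subsection{Networks}
A thin beam aimed at a vertex is cut in two, and in reversed time two beams are
joined. A ray in the beam has a transverse position $x$ and a slope $y$. The
following model describes this to first order.

\begin{definition}
A \emph{network} is a finite directed graph in which each node is a split or a
merge. A \emph{split} has one incoming edge and one or two outgoing edges, which
are given different signs $\pm$ at this node. A \emph{merge} has one outgoing
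edge and two incoming edges, which are given different signs at this node. Each
edge $e$ carries two real numbers, its \emph{shift} $c_e$ and its \emph{kick}
$\e_e$, and the map
$$T_e(x,y)=(x+y+c_e,\ y+\e_e).$$
\end{definition}

A ray is a point $(x,y)$ which moves through the network. Crossing an edge $e$
takes one unit of time and applies $T_e$. At a split the ray takes the edge
which has the sign of $x$. It can pass a merge only if the edge by which it
arrives has the sign of $x$. If $x=0$, or if these rules give no continuation,
the ray stops. For a path $\pi$ we write $T_\pi$ for the composition of the maps
along~$\pi$.

In describing a network we will give each node $v$ a \emph{threshold}
$\theta_v$, and use the sign of $x-\theta_v$ in place of the sign of $x$. This
is only a change of coordinates. Replacing $x$ by $x-\theta_v$ at $v$, and $c_e$
by $c_e+\theta_v-\theta_{v'}$ for an edge from $v$ to $v'$, makes all thresholds
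zero. Shifts and kicks which are not mentioned are zero. A \emph{passive} node
is a split with threshold $0$ and only a positive outgoing edge. All positions
in our descriptions will be positive, so passive nodes merely subdivide paths.

\section{Combinatorial results}\label{sec3}

Our networks have two distinguished nodes, a split and a merge, called the
\emph{hubs}. An \emph{integer run} is a motion with integer $x$ and $y$ which
obeys the rules above, except at the hubs. It arrives at a hub exactly at the
threshold, and it may leave by any outgoing edge.

\subsection{A programmable network}
Let $Z=\{2,4,\dots,2N\}$. A \emph{program} is a finite sequence of instructions
acting on a position $x\in Z$. There are three kinds of instruction.
\begin{itemize}
\item The \emph{idle} instruction does nothing.
\item A \emph{swap} interchanges two given positions $z,z+2\in Z$.
\item A \emph{test} acts on four given positions $z,z+2,z+4,z+6\in Z$. The
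position $z$ is sent to the split hub. It becomes $z$ if it leaves by the
negative edge, and $z+2$ if it leaves by the positive edge. The positions $z+4$
and $z+6$ enter the merge hub by its negative and its positive edge
respectively, and both become $z+4$. The input $z+2$ is forbidden.
\end{itemize}
Positions which are not mentioned are fixed and do not meet a hub. Adding idle
instructions, we assume that the length $p$ of the program is even and that the
last instruction is idle.

The point of the next lemma is that its graph depends neither on $N$ nor on the
program.

\begin{lemma}\label{lprog}
There is a graph $\cP$ of splits and merges, with two hubs, an entrance edge and
an exit edge, which has the following property. For every $N$ and every program
one can choose integer shifts, kicks and thresholds such that:
\begin{enumerate}
\item An integer run which enters with $x\in Z$ and $y=0$ executes the program,
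provided that it meets no forbidden input, and leaves with $y=0$.
\item All these runs have the same duration, whose parity does not depend on $N$
or on the program.
\item If a run meets a hub during the $t$th instruction, then the time and the
slope at which it does so depend only on $t$. The number $t$ can be read off
from the path of the run between that hub and the exit.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=2N+2$. Choose even integers $F_1,\dots,F_p$ as follows. For an idle
instruction $F_t=0$, for a swap $z+F_t=L$, and for a test $z+F_t=2L$. Put
$F_0=0$. All sets $Z+F_t$ lie in $(0,3L)$. The set $Z+F_t$ meets $\{L,L+2\}$
only for a swap, and it meets $[2L,2L+6]$ only for a test.

The slope will be the program counter. Let $B>6L$ be a multiple of $p!$, let
$Y\ge10pB$ satisfy $Y\equiv1 \pmod B$, and put
$$y_t=Y+tB,\qquad 1\le t\le p.$$
These numbers are odd and lie in $[Y,\frac{11}{10}Y]$. They are pairwise
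coprime: a prime dividing $y_t$ and $y_{t'}$ divides $(t-t')B$, hence divides
$B$, whereas $y_t\equiv1\pmod B$.

\smallskip\noindent\emph{Links.}
Let $d_1,\dots,d_p$ be even integers. By the Chinese remainder theorem there is
an odd integer $A$ such that every $n_t=(A+d_t)/y_t$ is an integer and is at
least $5$. Each $n_t$ is odd. A \emph{link} is a path
$$v_0\to v_1\to v_2\to v_3\to v_4\to v_5$$
together with a return edge $v_3\to v_2$. The nodes $v_1,v_4$ are passive. The
node $v_2$ is a merge with threshold $3Y$, at which the return edge is positive.
The node $v_3$ is a split with threshold $A-3Y$, at which the return edge is
negative. The last edge has shift $-A$.

Suppose a ray leaves $v_0$ at time $0$ with coordinates $(x,y_t)$, where $x$ and
$x+d_t$ lie in $(0,3L)$. Until the last edge its position at time $j$ is
$x+jy_t$. It visits $v_2$ at the times $2,4,\dots$ and $v_3$ at the times
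$3,5,\dots$. We have
$$x+2y_t<3Y<x+4y_t,\qquad x+(n_t-4)y_t<A-3Y<x+(n_t-2)y_t.$$
So the ray passes $v_2$ each time, leaves the loop at time $n_t-2$, and arrives
at $v_5$ at time $n_t$ with coordinates $(x+d_t,y_t)$.

We use one \emph{reading link}, with $d_t=F_t-F_{t-1}$. All other links are
\emph{plain}: they have $d_t=0$ and a common value $A_0$ of $A$. By changing the
shift of its last edge, we can make a plain link add a constant to $x$.

\smallskip\noindent\emph{One instruction.}
After the reading link we place a tree of splits with odd thresholds, joined by
plain links, which separates the even positions into the classes
$$(0,L),\ \{L\},\ \{L+2\},\ (L+2,2L),\ \{2L\},\ \{2L+4\},\ \{2L+6\},\
(2L+6,3L).$$
Each class continues along plain links. We add $2$ to the class $\{L\}$ and
subtract $2$ from $\{L+2\}$. The class $\{2L\}$ goes to the split hub, which has
threshold $2L$, and we add $2$ on its positive branch. The class $\{2L+4\}$, and
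the class $\{2L+6\}$ after subtraction of $2$, go to the negative and the
positive edge of the merge hub, which has threshold $2L+4$. The resulting
classes lie in disjoint intervals, so a tree of merges with odd thresholds,
again joined by plain links, collects them. One more plain link follows, which
we call the final link.

Insert passive nodes and plain links so that all routes contain the same number
of links, and so that both hubs are reached after the same number of links. For
slope $y_t$ this graph maps $Z+F_{t-1}$ to $Z+F_t$ and executes the $t$th
instruction. Its timing depends only on $t$.

\smallskip\noindent\emph{The loop.}
The entrance edge has kick $y_1$ and leads to the node $v_0$ of the reading
link, which is passive. At the node $v_4$ of the final link the position is
$x+A_0-y_t$, with $0<x<3L<B/2$. We turn this node into a split with threshold
$A_0-y_p+B/2$. It separates $t=p$ from $t<p$. Both of its outgoing edges have
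shift $-A_0$. The edge for $t=p$ has kick $-y_p$ and is the exit edge. The other
has kick $B$ and leads, through a passive node, to the node $v_1$ of the reading
link. We turn $v_1$ into a merge with threshold $y_1+B/2$. The position there is
$x+y_t$, so this threshold separates $t=1$ from $t>1$.

Since $F_0=F_p=0$, this proves (1). Apart from the entrance edge a run crosses
an even number of links, each of odd duration, which gives (2). The number
$p-t$ is the number of later returns to the reading link, which completes the
proof of (3).
\end{proof}

\subsection{A network which reproduces itself}
For a node $v$ let $\hat v$ be the hub of the same kind as $v$. In the following
statement all thresholds are zero.

\begin{theorem}\label{thmnet}
Let $\delta>0$. There exist a network with two hubs, an integer $\lambda\ge2$, a
number $\rho>0$, a compact rectangle $K\subset\R^2$, numbers $\tau_v,s_v$ for
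each node $v$, and a path $\s(e)$ for each edge $e$, with the following
properties. The number $\mu=\lambda\rho$ satisfies
$\log\lambda<\delta\log(1/\mu)$, and $\tau_v=0$ if $v$ is a hub. Put
$$\varphi_v(x,y)=(\mu x+\rho\tau_vy,\ s_v+\rho y).$$
Then for every edge $e$, going from $v$ to $v'$:
\begin{enumerate}
\item[(a)] The path $\s(e)$ goes from $\hat v$ to $\hat v'$, meets no hub in
between, and has $\lambda+\tau_{v'}-\tau_v$ edges. If $v$ is a split, $\s(e)$
and $e$ begin with the same sign. If $v'$ is a merge, they end with the same
sign. Different edges give different paths.
\item[(b)] $T_{\s(e)}\circ\varphi_v=\varphi_{v'}\circ T_e$.
\item[(c)] For $(x,y)\in K$, the point $\varphi_v(x,y)$ and its images at the
intermediate nodes of $\s(e)$ lie in the interior of $K$. At these intermediate
nodes the position has the sign required by the path and modulus at least $3/4$.
If $|x|\ge1/2$, then $\mu x+\rho\tau_vy$ is nonzero and has the sign of $x$.
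\end{enumerate}
Moreover:
\begin{enumerate}
\item[(d)] There is a passive node $v_*$, with outgoing edge $e_*$, which every
$\s(e)$ visits at least twice. Along $\s(e_*)$, the sets of positions obtained
from $\varphi_{v_*}(K)$ at the first and at the second visit are at distance at
least $1$.
\end{enumerate}
\end{theorem}

The small sets $\varphi_v(K)$ are our gates. There is one for each node, all are
situated at the hubs, and the first return map between them is a copy of the
network.

\begin{proof}
Fix an integer $r\ge3$ with $1/(r-1)<\delta$. Since the construction refers to
itself, the order of the choices matters. We first fix the graph and write its
weights in terms of symbols. The program is determined by these formal
expressions alone. Only afterwards do the symbols receive values.

\smallskip\noindent\emph{Step 1: the symbols.}
Let $\cN$ be a list of symbols for positive integers. It consists of
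$$1,\ m,\ L,\ h_1,\ h_2,\ k,$$
and of two symbols for each shift, kick and threshold of $\cP$. Each of these
weights of $\cP$ will be the difference of its two symbols. Let $\xi\in(0,1/k)$
be the solution of
\begin{equation}\label{exi}
\xi^{r+1}=1-k\xi,
\end{equation}
and put
$$\rho=4\xi^r,\qquad \cA=\{\xi^r,\xi^{r+1},\dots,\xi^{2r},L\xi^r\}.$$
Let $J=2|\cN||\cA|+1$; this number depends only on $r$. We will have $N=Jm$ and
$L=2N+2$, so that $Z\subset(0,L)$ consists of $J$ consecutive blocks of $m$
positions.

\smallskip\noindent\emph{Step 2: the graph.}
A \emph{counter with $h$ turns} consists of a merge with threshold $L$, a split
with threshold $hL$, a forward edge from the merge to the split with shift $L$,
and a return edge. The return edge is negative at the split and positive at the
merge. The edge which leaves the counter has shift $-hL$. An integer run which
enters with $x\in Z$ and $y=0$ crosses the forward edge exactly $h$ times and
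leaves unchanged.

We define a graph $\cS$. It begins with a passive node $v_*$. Then a tree of
splits, with thresholds $2jm+1$, sends the $J$ blocks along $J$ routes, and a
tree of merges with the same thresholds collects them again. There is one route
for each pair $(\nu,a)$ with $\nu\in\cN$ and $a\in\cA\cup(-\cA)$, and one
\emph{empty} route with $(\nu,a)=(1,0)$. The route $(\nu,a)$ consists of three
counters in series, with
$$2k+h_1-\nu,\qquad 2\nu,\qquad 2k+h_2-\nu$$
turns. The forward edge of the middle counter has kick $a$. We call these kicks
\emph{small}, and we ignore them when we speak of integer runs. Using passive
nodes, we give all routes the same number of edges before the counters, and the
same number after them.

The network consists of $\cP$ and $\cS$ joined in a cycle. The exit edge of
$\cP$ ends at $v_*$, and the entrance edge of $\cP$ starts at the last node of
$\cS$. The time $\Delta$ of one trip round this cycle does not depend on the
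route, and by Lemma~\ref{lprog}(2) its parity depends only on the graph. Adding
a passive node if necessary, we make $\Delta$ even. The graph is now fixed. Let
$E$ be its set of edges.

\smallskip\noindent\emph{Step 3: the schedule.}
After the thresholds are reduced to zero, every shift and every kick which is
not small is a fixed integer combination of the expressions $\nu$ and $L\nu$,
$\nu\in\cN$. We have
\begin{gather*}
\rho\nu=4\nu\cdot\xi^r,\qquad \rho L\nu=4\nu\cdot L\xi^r,\qquad
\rho\xi^r=4\xi^{2r},\qquad \rho L\xi^r=4L\cdot\xi^{2r},\\
\rho\xi^{r+j}=4\xi^{r+j-1}-4k\cdot\xi^{r+j}\qquad(1\le j\le r),
\end{gather*}
where the last line follows from \eqref{exi}. Hence for each $e\in E$ both
$\rho c_e$ and $\rho(\e_e-c_e)$ are finite sums of terms $4\nu a$, with
$\nu\in\cN$ and $a\in\cA\cup(-\cA)$. These sums do not depend on the values of
the symbols.

For each edge $e$ we assign a route to each of the half-integers
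$\frac12,\frac32,\dots,R-\frac12$, where $R\ge2$ is common to all edges. For
each term $4\nu a$ of $\rho c_e$ we pick positive half-integers $t_1,t_2,t_3$.
We assign the route $(\nu,a)$ to them, and the route $(\nu,-a)$ to
$t_4=t_1+t_2+t_3$. For each term of $\rho(\e_e-c_e)$ we do the same at the
places $R-t_1,\dots,R-t_4$. If $R$ is large, all these places can be chosen
distinct. The remaining places get the empty route.

Let $(\nu_u,a_u)$ be the route assigned to $u-\frac12$. For every real $t$ we
then have
\begin{equation}\label{esched}
\sum_{u=1}^R2\nu_ua_u\bigl(t-(u-\tfrac12)\bigr)
=\rho c_e\,t+\rho(\e_e-c_e)(t-R).
\end{equation}

\smallskip\noindent\emph{Step 4: the program.}
Put $m=(R+1)|E|+4$. This fixes $N$ and $L$. Give the pairs $(e,u)$, with
$e\in E$ and $1\le u\le R$, distinct \emph{homes} in $Z$. The home of $(e,u)$ is
chosen in the block of the route which $e$ assigns to $u-\frac12$. We need a
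program which acts as follows.
\begin{itemize}
\item For $u<R$ it takes the home of $(e,u)$ to that of $(e,u+1)$, without
meeting a hub.
\item If $e$ ends at $v$, it takes the home of $(e,R)$ exactly once to a hub,
namely to $\hat v$, and then to the home of $(e',1)$, where $e'$ leaves $v$. If
$v$ is a merge, the hub is entered with the sign of $e$. If $v$ is a split, $e'$
has the sign with which the hub is left; nothing is required if $v$ has no edge
of that sign.
\end{itemize}
Swaps generate all permutations of $Z$, so between tests we can rearrange the
positions freely. We treat the nodes one at a time. For a node $v$, we move the
pairs $(e,R)$ with $e$ ending at $v$ to the appropriate inputs of a test, and we
move unused positions to its other places. We perform the test, and reserve its
outputs for the edges leaving $v$. At most $(R+1)|E|$ positions are ever in use,
so there is enough room. A test has separate places for a split and for a merge,
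and \emph{we treat the two nodes which are themselves hubs in one and the same
test}. A last permutation takes everything to its new home.

Lemma~\ref{lprog} now provides the weights of $\cP$, and we give the
corresponding symbols positive values accordingly. In each passage through $\cP$
we take as reference time the moment at which the hubs are met in the test
just mentioned. Let $\tau_v$ be the time, relative to the reference time, at
which a hub is met in the test of $v$, and let $s_v$ be the slope at that
moment. Thus $\tau_v=0$ for both hubs.

\smallskip\noindent\emph{Step 5: timing.}
If a run reaches the middle counter of the route $(\nu,a)$ at time $t$, the
small kicks occur at the times $t+1,t+3,\dots,t+4\nu-1$. Their sum is $2\nu a$
and their mean time is $t+2\nu$. The dependence of this mean time on $\nu$ is
cancelled by the first counter. So it follows the previous reference time by
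$P_1+2h_1+4k$, and precedes the next one by $P_2+2h_2+4k$. Here the integers
$P_1,P_2$ do not depend on the route or on $h_1,h_2,k$. Since $\Delta$ is even,
$P_1\equiv P_2\pmod2$. We choose $h_1,h_2\ge1$ so that both time intervals equal
$\Delta/2$.

Only $k$ is still free. We take it larger than all other members of $\cN$, and
put $\lambda=R\Delta$. From now on constants are independent of $k$. In
particular $\lambda\asymp k$ and $\rho\asymp k^{-r}$.

\smallskip\noindent\emph{Step 6: verification.}
Let $e$ go from $v$ to $v'$. Consider the integer run which leaves $\hat v$ at
time $\tau_v$ during the test of $v$, with the sign of $e$ if $v$ is a split. It
passes through $\cS$ at the homes of $(e,1),\dots,(e,R)$ in turn, and then
arrives at $\hat v'$ at time $\lambda+\tau_{v'}$ with slope $s_{v'}$. Let
$\s(e)$ be its path. By Lemma~\ref{lprog}(3) this path determines the test at
which it starts. Together with its first edge this determines $e$. So (a) holds.

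Now apply the maps along $\s(e)$, including the small kicks, to
$\varphi_v(x,y)$. The difference $(\tilde x,\tilde y)$ between the result and
the integer run evolves by $\tilde x\mapsto\tilde x+\tilde y$ and by the small
kicks. Before the first small kick, $\tilde x(t)=\mu x+\rho yt$. The $u$th
passage through $\cS$ contributes kicks of sum $2\nu_ua_u$ and mean time
$(u-\frac12)\Delta$. By \eqref{esched}, after the last small kick
$$\tilde x(t)=\mu x+\rho yt+\rho c_et+\rho(\e_e-c_e)(t-\lambda).$$
At $t=\lambda+\tau_{v'}$ this gives
$$\tilde x=\mu(x+y+c_e)+\rho\tau_{v'}(y+\e_e),\qquad \tilde y=\rho(y+\e_e),$$
which is (b).

With thresholds reduced to zero, our integer runs satisfy $|x|\le C_0k$ and
$|y|\le C_0$ for some constant $C_0$. Let
$$K=\{|x|\le C_0k+1,\ |y|\le C_0+1\}.$$
The small kicks along $\s(e)$ have total absolute value at most $2RkL\xi^r$.
Hence for $(x,y)\in K$ we have $\tilde y=O(k^{1-r})$ and $\tilde x=O(k^{2-r})$
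all along the path. For large $k$ both have modulus at most $1/4$. Away from the
hubs the position of an integer run is a nonzero integer. This gives the first
two assertions of (c). The third holds for large $k$, since
$\mu x+\rho\tau_vy=\rho(\lambda x+\tau_vy)$ and $\tau_vy=O(1)$. Distinct homes
are at distance at least $2$, which gives (d). Finally
$\log\lambda/\log(1/\mu)\to1/(r-1)<\delta$ as $k\to\infty$.
\end{proof}

\section{Billiard results}\label{sec4}

\subsection{A fractal trajectory in a convex polygon}

\begin{theorem}\label{thm1}
For every $\delta\in(0,1)$ there are a convex polygon and a non-periodic
trajectory $\gamma$ in it such that
$$1<\dim_H\overline\gamma\le\dim_{UB}\overline\gamma<1+\delta.$$
In particular $\gamma$ is nowhere dense. The closure of the corresponding orbit
of the billiard map is a Cantor set.
\end{theorem}

By Lemma~\ref{lfin} the trajectory $\gamma$ has infinitely many directions.

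Fix the network of Theorem~\ref{thmnet}. We need two lemmas. The first replaces
the maps $T_e$ by Euclidean isometries, and the second realizes these isometries
by reflections in a convex polygon.

For $\eta>0$ let $(x,y)_\eta$ be the oriented line $t\mapsto t+i\eta(x+yt)$ in
$\C$. Put
$$\eta_j=\rho^j\eta,\qquad F_{j,v}(w)=e^{i\eta_js_v}(\lambda w-\tau_v).$$

\begin{lemma}\label{liso}
There is $\kappa>0$ such that for all small $\eta$ there are isometries
$g_{j,e}(w)=e^{i\eta_j\e_e}w+b_{j,e}$, $j\ge0$, which satisfy
\begin{equation}\label{econj}
g_{j,\s(e)}\circ F_{j,v}=F_{j,v'}\circ g_{j+1,e}
\end{equation}
for every edge $e$ from $v$ to $v'$, and, uniformly in $j$ and $\eta$,
\begin{equation}\label{eb}
b_{j,e}=-1+i\eta_j(c_e-\e_e)+O(\eta_j^{1+\kappa}).
\end{equation}
Here $g_{j,\s(e)}$ is the composition along the path $\s(e)$.
\end{lemma}

\begin{proof}
We use two direct computations. If $\ell,d,\e$ are real, an isometry
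$w\mapsto e^{i\eta\e}w-\ell+i\eta d+o(\eta)$ acts on the lines $(x,y)_\eta$ by a
map which converges, as $\eta\to0$, to
\begin{equation}\label{elim}
(x,y)\mapsto\bigl(x+\ell(y+\e)+d,\ y+\e\bigr).
\end{equation}
Likewise $F_v=F_{0,v}$ sends $(x,y)_{\rho\eta}$ to $(x',y')_\eta$, where
$(x',y')\to\varphi_v(x,y)$. Both convergences are in $C^1$ on compact sets.

For $b\in\C^E$ put $g_e(w)=e^{i\eta\e_e}w+b_e$. Then
$F_{v'}^{-1}\circ g_{\s(e)}\circ F_v$ is an isometry. By the second coordinate
of Theorem~\ref{thmnet}(b), its angle of rotation is exactly $\rho\eta\e_e$. Let
$G_\eta(b)_e$ be its translation part. The map $G_\eta:\C^E\to\C^E$ is affine
and depends analytically on $\eta$. We denote its linear part by $M_\eta$.
Equation \eqref{econj} says that $b_{j+1}=G_{\eta_j}(b_j)$.

Let $\beta(\eta)_e=-1+i\eta(c_e-\e_e)$. Changing the sign of $\eta$ conjugates
$G_\eta(\beta(\eta))_e$, so this number has the form
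$-\ell+i\rho\eta d+O(\eta^2)$ with $\ell,d$ real. The action of the
corresponding isometry on the lines $(x,y)_{\rho\eta}$ converges to
$\varphi_{v'}^{-1}\circ T_{\s(e)}\circ\varphi_v=T_e$. Comparing with
\eqref{elim} we get $\ell=1$ and $d=c_e-\e_e$. Thus
$$G_\eta(\beta(\eta))=\beta(\rho\eta)+O(\eta^2).$$

We remove the error by the usual shadowing argument. Choose $\kappa\in(0,1)$
such that $H=\rho^{-1-\kappa}M_0$ has no eigenvalue of modulus $1$. With
$b_j=\beta(\eta_j)+\eta_j^{1+\kappa}u_j$ the recursion becomes
\begin{equation}\label{eu}
u_{j+1}=Hu_j+H_ju_j+r_j,\qquad \|H_j\|=O(\eta),\quad |r_j|=O(\eta^{1-\kappa}),
\end{equation}
where $H_j$ and $r_j$ do not depend on $u$. Let $\Pi_s,\Pi_u$ be the spectral
projections of $H$ for the inside and the outside of the unit circle. For a
bounded sequence $f$ the formula
$$(\Gamma f)_j=\sum_{0\le l<j}H^{j-1-l}\Pi_sf_l-\sum_{l\ge j}H^{j-1-l}\Pi_uf_l$$
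gives a solution of $u_{j+1}=Hu_j+f_j$, and $\Gamma$ is a bounded operator on
$\ell^\infty$. For small $\eta$ the map $u\mapsto\Gamma((H_ju_j+r_j)_j)$ is a
contraction of the unit ball. Its fixed point solves \eqref{eu}.
\end{proof}

\begin{lemma}\label{ltable}
For every network there is $\zeta>0$ with the following property. Given
isometries $g_e(w)=e^{i\omega_e}w+b_e$ with $|\omega_e|<\zeta$ and
$|b_e+1|<\zeta$, there is a convex polygon which realizes them in this sense.
Let $e_0e_1\dots$ be a path, and let $\ell_0,\ell_1,\dots$ be lines with
$\ell_{l+1}=g_{e_l}\ell_l$. Suppose that their intercepts and slopes have
modulus less than $\zeta$, and that the intercepts are nonzero and have the
signs required by the path. Then these lines fold to a billiard trajectory.

The part of the trajectory which belongs to $e_l$ consists of a fixed number of
chords. Each lies on the image of $\ell_l$ under an isometry which depends only
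on the edge $e_l$ and on the number of the chord. The sequence of sides which
are hit determines the path.
\end{lemma}

\begin{proof}
We represent each edge by a broken line close to a regular star polygon whose
chords are almost diameters of the unit circle.

Choose distinct numbers $f_v\in(0,\frac12)$ for the nodes. For each edge $e$
from $v$ to $v'$ choose a piecewise linear function $f_e:[0,1]\to(0,\frac12)$
with $f_e(0)=f_v$ and $f_e(1)=f_{v'}$, whose break points are rational. We
require that the graphs meet in only finitely many points, none of which is an
interior corner of a graph. Two edges which leave the same split, or enter the
same merge, then have different slopes there. The order of these slopes is at
our disposal and is fixed below. Choose closed nondegenerate intervals
$I_e\subset(0,1)$ over which the graph of $f_e$ meets no other graph.

Let $n$ be a large multiple of $4$ and of the denominators of the break points.
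The broken line of $e$ has the vertices
$$z_{e,l}=\exp\Bigl(\frac{2\pi i}{n}\bigl(l(\tfrac n2-1)+f_e(l/n)\bigr)\Bigr),
\qquad 0\le l\le n.$$
It runs from $z_v=\exp(2\pi if_v/n)$ to $z_{v'}$. Since $\frac n2-1$ is prime to
$n$, points whose indices $l$ differ modulo $n$ are at angular distance at least
$\pi/n$. Each chord has central angle $\pi-2\pi/n+O(n^{-2})$, and hence length
$2\cos(\pi/n)+O(n^{-3})$. So the broken line has length
$\Lambda+O(n^{-2})$, where $\Lambda=2n\cos(\pi/n)$. Multiply the points with
$l/n\in I_e$ by a common real factor. By the intermediate value theorem, a
factor $1+O(n^{-3})$ makes the length exactly $\Lambda$.

At each interior vertex of a broken line we draw the \emph{mirror}, that is, the
line for which the law of reflection holds. At $z_v$ we draw one mirror for each
pair of an incoming and an outgoing edge. The inner unit normal $\mathbf n$ of a
mirror at $z$ differs from $-z$ by $O(n^{-2})$. If $z'$ is another of our points
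and $d=|z'-z|>0$, then
\begin{equation}\label{econv}
\langle z'-z,\mathbf n\rangle=\tfrac12d^2+O(dn^{-2})+O(n^{-3}).
\end{equation}
Call the points $z_v$, the points at break points, the displaced points and
their neighbours on the broken lines \emph{exceptional}. For some $c>0$
independent of $n$, each exceptional point is at distance at least $c/n$ from
all other points. So \eqref{econv} is positive for large $n$ if $z$ or $z'$ is
exceptional. Otherwise both points lie on the unit circle, the mirror is tangent
to it, and the left side equals $d^2/2$.

Hence the inner half planes of the mirrors intersect in a convex polygon, and
each of our points lies strictly inside the half plane of every mirror drawn at
another point. A point with one mirror is interior to a side. A point $z_v$ with
two mirrors is a vertex, with angle close to $\pi$. The broken lines are
billiard paths. We rescale so that $\Lambda=1$.

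Give each edge arriving at $z_v$ the positively oriented orthonormal frame with
origin $z_v$ whose first axis points along the motion. Give each edge leaving
$z_v$ the negatively oriented one. Each mirror at $z_v$ reflects the
corresponding incoming frame to the outgoing frame, so a ray which is reflected
in it keeps its coordinates. At a vertex, the sign of the intercept decides
which of the two sides a nearly axial ray hits. A convex corner is determined by
its two inner normals. Therefore the edge which corresponds to the positive sign
is determined by the order of the two slopes chosen above, by a rule which does
not depend on $n$, and reversing the order interchanges the two edges. We choose
the orders which give the signs of the network.

Each broken line has an odd number $n-1$ of interior reflections. Hence the
change of coordinates from its first frame to its last frame, along the
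unfolding, preserves orientation. It is therefore $w\mapsto w-1$.

It remains to replace this map by $g_e$. Take two of the mirrors at points
$z_{e,l}$ with $l/n\in I_e$; no other reflection uses them. Turning such a
mirror about its point composes the change of coordinates with a rotation about
the corresponding point of the unfolded axis. Moving it parallel to itself
composes it with a translation along the unfolded normal, which is not
perpendicular to the axis. Infinitesimal rotations about two points of the axis
and one such translation span the Lie algebra of plane motions. By the inverse
function theorem, small movements of these mirrors produce all $g_e$ close to
$w\mapsto w-1$, independently for the different edges. The strict inequalities
above persist, and rays in a fixed neighbourhood of the axis meet the same
sides. Finally, these private sides show which edge is being crossed.
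\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $T_{j,e}$ be the action of $g_{j,e}$ on the coordinates of the lines
$(x,y)_{\eta_j}$. Let $\varphi_{j,v}$ be the action of $F_{j,v}$, from the lines
$(x,y)_{\eta_{j+1}}$ to the lines $(x,y)_{\eta_j}$. By \eqref{eb} these maps
converge to $T_e$ and $\varphi_v$ as $\eta\to0$, in $C^1$ on compact sets and
uniformly in $j$. The network with the maps $T_{j,e}$ will be called
\emph{level $j$}.

Call a ray at a node \emph{admissible} if it can pass this node, its coordinates
lie in $K$, and $|x|\ge1/2$ unless the node is a hub. We claim that for small
$\eta$ the following holds for all $j$.
\begin{itemize}
\item[$(*)$] Let a ray $(x,y)$ of level $j+1$ be admissible at $v$ and leave by
the edge $e$ to $v'$. Then the ray $\varphi_{j,v}(x,y)$ of level $j$ at $\hat v$
has the same sign of position and follows $\s(e)$. It is admissible at every
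node before the last, and it arrives with coordinates
$\varphi_{j,v'}(T_{j+1,e}(x,y))$.
\end{itemize}
If $v$ is not a hub, the sign is preserved by Theorem~\ref{thmnet}(c) and
compactness. If $v$ is a hub, then $\tau_v=0$, so $F_{j,v}$ is a similarity
which fixes the origin. It preserves the side on which a line passes the origin,
however small $x$ is. The assertions about the intermediate nodes follow from
the margins in (c), and the last assertion is \eqref{econj}. By (a), the signs
at the merge hub match as well, so consecutive admissible steps of level $j+1$
give consecutive paths of level $j$.

\smallskip\noindent\emph{The trajectory.}
Let $K_*=K\cap\{x\ge1/2\}$ be the set of admissible rays at $v_*$. For
$q\in\{1,2\}$ define $\Psi_j^q:K_*\to K_*$ by applying $\varphi_{j,v_*}$ and
then following $\s(e_*)$ on level $j$ until the $q$th visit to $v_*$. By
compactness there are points $p_j\in K_*$ with $p_j=\Psi_j^1(p_{j+1})$ for all
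$j\ge0$.

Each $p_j$ makes at least one admissible step. By $(*)$ and (d), if $p_{j+1}$
makes $l\ge1$ admissible steps, then $p_j$ makes at least $l+1$, and their edges
are determined by those of $p_{j+1}$. It follows that every $p_j$ is admissible
forever, and that all $p_j$ follow the same infinite path $\pi$. This path is
obtained from $\s(\pi)$ by deleting an initial part, and it contains $e_*$
infinitely often.

The path $\pi$ is not periodic. Suppose that its least period is $l$. Then
$\s(\pi)$ is periodic. Any period of $\s(\pi)$ maps visits to the hubs to visits
to the hubs, so by (a) the least period is $\lambda l$. But a tail of $\s(\pi)$
equals $\pi$, a contradiction.

For small $\eta$ we can apply Lemma~\ref{ltable} to the isometries $g_{0,e}$ and
to the orbit of $p_0$. We obtain a convex polygon and a non-periodic trajectory
$\gamma$. From now on $\eta$ is fixed, and constants are independent of $j$.

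\smallskip\noindent\emph{The upper bound.}
As in \cite{ST}, we compare the number of beams with their width. By $(*)$, for
each $j\ge1$ the orbit of $p_0$ is a tail of a concatenation of \emph{blocks}.
A block comes from one admissible step of level $j$, along some edge $e$. It
follows the path $\s^j(e)$, which has $O(\lambda^j)$ edges by (a).

Consider two blocks with the same $e$. On level $j$ the intercepts and slopes of
their lines differ by $O(\rho^j)$. The passage to level $0$ is a similarity of
ratio $\lambda^j$, and it sends the point $\tau_v/\lambda$ to the origin, where
$v$ is the initial node of $e$. So on level $0$ the initial intercepts differ by
$O(\mu^j)$ and the slopes by $O(\rho^j)$. The blocks have length $O(\lambda^j)$,
and therefore they stay $O(\mu^j)$-close throughout, in position and in
direction.

Thus $\overline\gamma$ is covered by $O(\lambda^j)$ strips of bounded length and
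of width $O(\mu^j)$, and
$$\dim_{UB}\overline\gamma\le1+\frac{\log\lambda}{\log(1/\mu)}<1+\delta.$$
In the same way the orbit of the billiard map is covered by $O(\lambda^j)$ sets
of diameter $O(\mu^j)$. Its closure has dimension less than $1$, so it is totally
disconnected. Any given point of the orbit lies in the first block when $j$ is
large, and $e_*$ recurs in $\pi$. Hence this point is a limit of later points,
which differ from it because $\gamma$ is not periodic. So the closure is a
Cantor set.

\smallskip\noindent\emph{The lower bound.}
For $q\in\{1,2\}^j$ put
$$K_q=\Psi_0^{q_0}\circ\dots\circ\Psi_{j-1}^{q_{j-1}}(K_*).$$
These compact sets are nested, and they have diameter $O(\mu^j)$ by the estimate
above. Each contains a point of the orbit of $p_0$, namely the image of a later
visit of $p_j$ to $v_*$. So $C=\bigcap_j\bigcup_{q\in\{1,2\}^j}K_q$ lies in the
closure of this orbit.

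The maps $\Psi_j^q$ are bi-Lipschitz, uniformly in $j$. By (d), the sets
$\Psi_j^1(K_*)$ and $\Psi_j^2(K_*)$ are at distance at least $1/2$, provided
that $\eta$ was chosen small. Hence for some $c>0$ distinct sets $K_q$,
$q\in\{1,2\}^j$, are at distance at least $c^j$. The coding map from $C$ onto
$\{1,2\}^{\N}$ is therefore H\"older, and $\dim_HC>0$. The set
$\overline\gamma$ contains an isometric copy of the union of the lines
$(x,y)_\eta$, $(x,y)\in C$, over a fixed interval of $t$. Lemma~\ref{lmar} gives
$\dim_H\overline\gamma>1$.
\end{proof}

\subsection{Gates exclude fractal trajectories in right triangles}

We use the following theorem from \cite{O}: in a triangle with at least one
angle which is an irrational multiple of $\pi$, the billiard flow is ergodic for
the Liouville measure. We need only the consequence that any two nonempty open
sets of the phase space are joined by a billiard path.

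\begin{theorem}\label{thm2}
For every right triangle and every open disc $D$ in it there is a number $N$
such that each finite billiard path with more than $N$ directions meets $D$.
Consequently every trajectory with infinitely many directions is dense in the
triangle, and every non-periodic trajectory is dense in some open set.
\end{theorem}

\begin{proof}
The consequences follow from the first assertion and Lemma~\ref{lfin}. In a
rational triangle the number of directions of a path is bounded. So let $P,Q$ be
the acute vertices, and assume that the angle $\alpha$ at $P$ is not a rational
multiple of $\pi$.

We use the level structure of \cite{CHK,GT,ST} in the following form. Glue two
copies of the triangle along their legs. The result is a disc with one interior
cone point, of angle $\pi$, and it is bounded by two hypotenuses joining $P$ to
$Q$. Glue copies $S_n$, $n\in\Z$, of this disc in a chain along the hypotenuses,
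and call $S_n$ the $n$th level. A finite union of consecutive levels is again a
disc bounded by two hypotenuses joining $P$ to $Q$.

All holonomy on the chain is $\pm1$, so directions are defined on it modulo
$\pi$. With a suitable orientation, the shift $S_n\to S_{n+1}$ adds $2\alpha$ to
them. A billiard path unfolds to a geodesic of constant direction, and each
level accounts for at most four of its directions in the table.

Let $U_P$ be the set of unit vectors based in $D$ whose direction is that of a
segment from $P$ to some point of $D$. Define $U_Q$ in the same way. These sets
are open and nonempty, so there is a billiard path from $U_P$ to $U_Q$. Unfold
it, and complete it to a curve from $P$ to $Q$ with five pieces:
\begin{enumerate}
\item a segment from $P$ to $D$, parallel to the beginning of the path;
\item a segment inside $D$;
\item the path itself;
\item a segment inside $D$;
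\item a segment from $D$ to $Q$, parallel to the end of the path.
\end{enumerate}
Here $D$ means the copy of $D$ in the first or the last triangle of the
unfolding. The pieces (1), (3) and (5) have a common direction $\psi$ modulo
$\pi$. We call the curve a \emph{gate} of direction $\psi$; its openings are the
pieces (2) and (4).

Turning the initial direction of the path slightly, we obtain gates for all
$\psi$ in an open interval $I$. They lie in the levels $|n|<n_0$, for some
$n_0$. The rotation by $2\alpha$ of $\R/\pi\Z$ is minimal. Hence there is $n_1$
such that, for every $\theta$, any $n_1$ consecutive integers include an $n$
with $\theta-2n\alpha\in I$. For such $n$, shifting by $n$ levels gives a gate
of direction $\theta$. Apart from its endpoints it lies in the interior of the
disc $W=S_{n-n_0}\cup\dots\cup S_{n+n_0}$.

Now take a billiard path with more than $N=4(n_1+2n_0+2)$ directions, and let
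$\theta$ be the direction of its unfolding. The unfolding visits more than
$n_1+2n_0+2$ consecutive levels. So it contains an arc which crosses such a disc
$W$ from one hypotenuse to the other. The gate joins $P$ to $Q$ inside $W$, so
the arc meets it. If it meets an opening, it meets $D$. If it meets one of the
other three pieces, it is parallel to that piece. Since the arc ends only on the
boundary of $W$, it then runs along the piece up to its endpoint in $D$.
\end{proof}

\begin{thebibliography}{DRS}
\footnotesize

\bibitem[CHK]{CHK} B.~Cipra, R.~Hanson and A.~Kolan, {\it Periodic trajectories
in right-triangle billiards}, Phys.~Rev.~E 52 (1995) 2066--2071.

\bibitem[DRS]{DRS} B.~Durand, A.~Romashchenko and A.~Shen, {\it Fixed-point tile
sets and their applications}, J.~Comput.~System Sci.~78 (2012) 731--764.

\bibitem[F]{F} K.~Falconer, {\it Fractal geometry: mathematical foundations and
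applications}, Wiley, Chichester, 1990.

\bibitem[Gac]{Gac} P.~G\'acs, {\it Reliable computation with cellular automata},
J.~Comput.~System Sci.~32 (1986) 15--78.

\bibitem[Gal]{Gal} G.~Galperin, {\it Non-periodic and not everywhere dense
billiard trajectories in convex polygons and polyhedrons}, Comm.~Math.~Phys.~91
(1983) 187--211.

\bibitem[GKT]{GKT} G.~Galperin, T.~Kr\"uger and S.~Troubetzkoy, {\it Local
instability of orbits in polygonal and polyhedral billiards},
Comm.~Math.~Phys.~169 (1995) 463--473.

\bibitem[GT]{GT} E.~Gutkin and S.~Troubetzkoy, {\it Directional flows and strong
recurrence for polygonal billiards}, in Proceedings of the International
Congress of Dynamical Systems, Montevideo (1996) 21--45.

\bibitem[KH]{KH} A.~Katok and B.~Hasselblatt, {\it Introduction to the modern
theory of dynamical systems}, Cambridge University Press, Cambridge, 1995.

\bibitem[O]{O} OpenAI, {\it Ergodicity of triangular billiards with an
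irrational angle}, preprint, September 2026, github.com/openai/math.

\bibitem[RTY]{RTY} J.~Reif, J.~Tygar and A.~Yoshida, {\it Computability and
complexity of ray tracing}, Discrete Comput.~Geom.~11 (1994) 265--287.

\bibitem[SBJ]{SBJ} J.~Slipantschuk, O.~Bandtlow and W.~Just, {\it Non-periodic
not everywhere dense trajectories in triangular billiards}, arXiv:2406.17734.

\bibitem[ST]{ST} J.~Schmeling and S.~Troubetzkoy, {\it Inhomogeneous Diophantine
approximation and angular recurrence for polygonal billiards},
arXiv:math/0105150.

\bibitem[To]{To} G.~Tokarsky, {\it On non-periodic and non-dense billiard
trajectories, Part 1 and Part 2}, arXiv:1509.02609.

\end{thebibliography}
\end{document}
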